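\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}{Fact}
\newcommand{\eps}{\epsilon}
\newcommand{\ed}{\mathrm{ed}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}
\title{Nearest Neighbor Search under Edit Distance with\\ Doubly Logarithmic Approximation in Near Linear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider approximate nearest neighbor search among $n$ strings of length at most $m$ under edit distance. For polynomial space and sublinear query time, the best approximation in the literature is $2^{O(\sqrt{\log m\log\log m})}$, obtained by embedding the strings into $\ell_1$. We achieve approximation $O(\log\log m)$ with space $n^{1+\eps}\poly(m)$, query time $n^{o(1)}\poly(m)$ and polynomial preprocessing time, for every fixed $\eps>0$. No embedding into $\ell_1$ has distortion this small. We also achieve approximation $3+\eps$ with query time $\poly(m)$ and space $n^{\poly(\log m)}$, where the earlier constant factor approximation needs space $n^{m^{\Omega(1)}}$. Our method does not embed the metric. The query solves a zero-sum game against a sample of the database. This yields tests that its neighbor passes and almost no other database string passes. A relative entropy argument then compresses the tests until they can serve as hash values.
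\end{abstract}

\section{Introduction}

The edit distance $\ed(x,y)$ of two strings is the least number of insertions, deletions and substitutions that turn $x$ into $y$. We want to preprocess $n$ strings of length at most $m$ so that, given a query string, we can quickly find a database string that is nearly as close to it as the closest one. This is a basic task in sequence analysis, spelling correction and duplicate detection. The goal is space close to linear in $n$, query time far below $n$, and only polynomial dependence on $m$.

For Euclidean and Hamming distance this goal has been met. Indyk and Motwani \cite{IM98} and Kushilevitz, Ostrovsky and Rabani \cite{KOR98} removed the exponential dependence on the dimension. Panigrahy \cite{Pan06} obtained fast queries in near linear space by bounding the cost of guessing the neighbor's hash value in terms of its entropy. The trade-off for hashing was later determined in \cite{ALRW17}. Attention has since turned to which other distances allow efficient search, and edit distance is one of the main unresolved cases \cite{ANNRW17}.

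Two general results are known. Ostrovsky and Rabani \cite{OR07} embed edit distance into $\ell_1$ with distortion $2^{O(\sqrt{\log m\log\log m})}$. To our knowledge this is the best published approximation with polynomial space and sublinear query time. Every embedding into $\ell_1$ has distortion $\Omega(\log m)$ \cite{KR09}. Indyk \cite{Ind04} obtains, for each fixed $\eps>0$, a constant approximation with space about $n^{m^{\eps}}$. Better bounds are known for strings without repeated letters \cite{AIK09} and for small search radii \cite{McC21}. For approximation close to $1$, polynomial preprocessing forces nearly linear query time under the Strong Exponential Time Hypothesis \cite{Rub18}.

We improve both general results. In near linear space we obtain approximation $O(\log\log m)$, the same order that Indyk \cite{Ind01} obtains for $\ell_\infty^m$. In quasi-polynomial space we obtain approximation $3+\eps$.

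The proof has two parts. In the first, the query is cut into blocks along a binary tree, and each block is represented by a distribution over substrings of sampled database strings. Each node of the tree gives a test: does a string contain adjacent substrings that fit the two children much better than their concatenation fits the parent? Along an alignment of the query with its neighbor, the scores of these tests telescope to a large sum. The key step (Lemma \ref{exist}) is that the distributions can be chosen so that no sampled string has a large score, even if it may use unrelated positions for different tests. This follows from the minimax theorem and the symmetry of the metric, and it loses nothing from one level of the tree to the next.

A test can be described approximately by $\poly(\log m)$ bits, which gives the factor $3+\eps$. In the second part we try to guess the query's tests from a stored dictionary. Either the guesses can be improved at a small cost in distance, or the obstruction to improving them is an efficient hash function. The relative entropy between a test and its guess has to fall from $O(\log m)$ to $1/\poly(\log m)$, and this takes $O(\log\log m)$ rounds.

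Several ingredients come from earlier work. Hashing that separates the query only from typical database points is the idea behind \cite{ANNRW18,KNT21} and average-distortion sketching \cite{BBM25}. Tree decompositions of edit distance appear in \cite{AKO10}. The minimax argument was suggested by the proof of the dense model theorem \cite{RTTV08}. Growing a radius until a quantity stops shrinking is Indyk's argument for $\ell_\infty$ \cite{Ind01}. We also use rejection sampling from a shared list \cite{HJMR10}, the minimax property of relative entropy \cite{Top79}, conditioning on a random number of samples \cite{RT12}, and sparse covers \cite{AP90}.

\section{Results}

\begin{itemize}
\item $P$: the database, a set of $n\ge2$ distinct strings. Database strings and queries have length at most $m$, over an alphabet of at most $m$ letters. Thus $n\le m^{2m}$.
\item $B(c,K)$: the set of strings of length at most $m$ within distance $K$ of $c$.
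\item $q,x^*$: the query and a nearest neighbor of it in $P$.
\end{itemize}

A data structure has approximation $A$ if for every fixed query it returns, with probability at least $2/3$, some $z\in P$ with $\ed(q,z)\le A\cdot\ed(q,x^*)$. Since $m$ is only an upper bound, we assume throughout that it is large in terms of $\eps$. Both of our data structures have the following form.

\medskip\noindent{\bf Construction.} For each distance scale, cover $P$ by clusters, and build random trees on each cluster. A node is responsible for a set $C\subseteq P$. It stores a sample $Z$ of $C$ and a list of messages. Each message has a {\em filter}, which is a small subset of $C$, and a child responsible for that filter.

\medskip\noindent{\bf Search.} Keep a current answer, which selects a scale and a cluster. Walk down each tree of that cluster. At each node compare $q$ with the sample, choose a message, and move to its child. Repeat as long as the current answer improves.

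\begin{theorem}\label{main}
For every fixed $\eps\in(0,1)$ there is a data structure for edit distance with approximation $O(\eps^{-3}\log\log m)$, space $n^{1+\eps}m^{O(1/\eps^2)}$ and query time $n^{4\log\log m/\log m}\,m^{O(1/\eps^2)}$. It can be built in time polynomial in $n$ and $m$.
\end{theorem}

The first factor of the query time is $n^{o(1)}$, because $n\le m^{2m}$.

\begin{theorem}\label{three}
For every fixed $\eps\in(0,1)$ there is a data structure for edit distance with approximation $3+\eps$, query time $\poly(m)$, and space and preprocessing time $n^{O(\eps^{-3}\log^5m)}$.
\end{theorem}

Section \ref{prelim} collects standard facts and a sampling lemma. Section \ref{tests} constructs the tests, and from them the filters for Theorem \ref{three}. Section \ref{linear} compresses the tests and proves both theorems. Section \ref{impl} explains why the optimization problems that arise can be solved in polynomial time.

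\section{Preliminaries}\label{prelim}

\begin{itemize}
\item $x[p,p']$: for $0\le p\le p'\le m$, the string formed by those of the positions $p+1,\dots,p'$ that exist in $x$. Substrings may be empty.
\item $D(\beta\|\alpha)=\sum_\sigma\beta(\sigma)\ln\frac{\beta(\sigma)}{\alpha(\sigma)}$: relative entropy. It is nonnegative and convex, and it satisfies Pinsker's inequality $\|\beta-\alpha\|_1\le\sqrt{2D(\beta\|\alpha)}$.
\item A distribution in place of an argument of a function denotes the average over that argument. Different arguments are drawn independently.
\end{itemize}

We use Hoeffding's inequality: an average of $k$ independent variables in $[-1,1]$ exceeds its mean by $\gamma$ with probability at most $e^{-k\gamma^2/2}$. We also use the minimax theorem: a continuous convex-concave function on a product of compact convex sets has a saddle point. The next two facts come from concatenating and cutting optimal alignments.

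\begin{fact}\label{sub}
Edit distance is a metric, and $\ed(a_0a_1,b_0b_1)\le\ed(a_0,b_0)+\ed(a_1,b_1)$. Given $b_0$ and $b_1$, every string has a split $a_0a_1$ for which equality holds. If $\ed(y,c)\le K$ for an integer $K\ge1$, we can write $y=y_1\cdots y_K$ and $c=c_1\cdots c_K$ with $\ed(y_j,c_j)\le1$ for all $j$.
\end{fact}

\begin{fact}\label{align}
For strings $x,x'$ of length at most $m$ there is a nondecreasing map $\phi$ from $\{0,\dots,m\}$ to itself, fixing $0$ and $m$, such that for all $0=p_0\le\dots\le p_K=m$,
\[
\sum_j\ed\big(x[p_{j-1},p_j],\,x'[\phi(p_{j-1}),\phi(p_j)]\big)\le\ed(x,x').
\]
\end{fact}

The next lemma lets the query draw a message from its own distribution, although the list of messages was fixed in advance. It plays the role that the guessing lemma plays in \cite{Pan06}.

\begin{lemma}\label{reject}
Let $\Pi$ be a distribution and $\Lambda$ a positive integer. Let $\nu\le\Lambda\Pi$ be a nonnegative measure of total mass at most $1$. Scan $\Lambda$ independent samples from $\Pi$, accept a sample $M$ with probability $\nu(M)/(\Lambda\Pi(M))$, and output the first one accepted. Then each $M$ is output with probability at least $\nu(M)/2$.
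\end{lemma}
\begin{proof}
Each sample is accepted with probability at most $1/\Lambda$. So the probability of outputting $M$ is at least $\frac{\nu(M)}\Lambda\sum_{j=0}^{\Lambda-1}(1-1/\Lambda)^j\ge(1-1/e)\nu(M)$.
\end{proof}

\section{Tests for a Set of Strings in a Ball}\label{tests}

We describe a single node. It is given a center $c\in P$, a radius $K=2^h$ with $2\le K\le m^2$, and a nonempty set $C\subseteq P\cap B(c,K)$. We assume $q\in B(c,K)$ and $x^*\in C$. The {\em measure} of a subset of $C$ is its size divided by $|C|$. A constant $\delta\in(0,1)$ and an integer $L=m^{O(1)}$ will be chosen later. Put
\[
W=16Kh,\qquad \gamma=\frac{\delta}{512h},\qquad\text{so that}\qquad16\gamma W=\delta K/2.
\]
The sample $Z$ consists of $Lm^3$ independent uniform elements of $C$. We write $\ed(x,Z)$ for $\min_{z\in Z}\ed(x,z)$.

\subsection{Labels, rules and parses}

A {\em label} $A$ has a height $i\in\{0,\dots,h\}$, a substring $c_A$ of $c$, and a further string $b_A$. The height and $c_A$ determine a symmetric function
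\[
\rho_A(a,b)=\max\{\ed(a,b),\ \ed(a,c_A)+\ed(b,c_A)-2^{i+1}\}.
\]
The second term is there only to keep the scores bounded. There are three kinds of label, each with a function $\Psi_A$ on strings.
\begin{itemize}
\item For $i=0$ we require $\ed(b_A,c_A)\le1$, and set $\Psi_A(a)=\ed(a,b_A)$.
\item For $0<i<h$ we require that $b_A$ is a substring of a string in $Z$, and set $\Psi_A(a)=\rho_A(a,b_A)-\ed(b_A,c_A)$.
\item For $i=h$ we require $c_A=c$ and $b_A\in Z$, and set $\Psi_A(a)=\frac12\ed(a,b_A)$.
\end{itemize}
Let $\psi_A(a)=\Psi_A(a)-\ed(a,c_A)$. The triangle inequality gives $|\psi_A(a)|\le2^{i+1}$. This holds for all $a$ when $i<h$, and for $a\in B(c,K)$ when $i=h$.

A {\em rule} of height $i\ge1$ is a tuple $\sigma=(A,A_0,A_1,t)$. Its labels have heights $i,i-1,i-1$ and satisfy $c_A=c_{A_0}c_{A_1}$, and its {\em toll} $t$ is $\pm2^{i+2}$. There are at most $Lm^8$ labels, so the set $\cR$ of rules has size at most $2L^3m^{24}$.

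A {\em site} is a triple $\omega=(p,p',p'')$ with $0\le p\le p'\le p''\le m$. The set $\Omega$ of sites has size at most $m^4$. Given $x\in C$, a site and a rule, put $a_0=x[p,p']$, $a_1=x[p',p'']$, and
\[
\Delta=\ed(a_0a_1,c_A)-\ed(a_0,c_{A_0})-\ed(a_1,c_{A_1})\le0.
\]
The {\em score} $g(x,\omega,\sigma)$ is defined by
\begin{equation}\label{score}
2^{i+4}g(x,\omega,\sigma)=\max\{\Delta,-2^{i+3}\}+\big[\psi_A(a_0a_1)-\psi_{A_0}(a_0)-\psi_{A_1}(a_1)\big]-t,
\end{equation}
except that $g=-1$ when $i=h$ and $(p,p'')\ne(0,m)$. The bracket has absolute value at most $2^{i+2}$, so $|g|\le1$. The right side of (\ref{score}) is at least
\begin{equation}\label{raw}
\Psi_A(a_0a_1)-\Psi_{A_0}(a_0)-\Psi_{A_1}(a_1)-t,
\end{equation}
and it is either equal to (\ref{raw}) or at most $0$.

A {\em parse} $T$ is a complete binary tree with $K$ leaves, together with cut points $0=p_0\le\dots\le p_K=m$. Each vertex has a label and each internal vertex has a toll. At each internal vertex $u$, the labels of $u$ and its children and the toll of $u$ must form a rule $\sigma_u$. The $j$th leaf owns the interval $[p_{j-1},p_j]$, and an internal vertex owns the union of the intervals of its children. The intervals of the two children of $u$ form a site $\omega_u$. If the leaves have labels $A_1,\dots,A_K$, define
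\[
\cost_x(T)=\sum_{j=1}^K\ed(x[p_{j-1},p_j],b_{A_j})+\text{(sum of the tolls)}.
\]
Let $Q_T$ be the distribution of $(\omega_u,\sigma_u)$ when we choose a height $i\in\{1,\dots,h\}$ uniformly and then a vertex $u$ of that height uniformly. A vertex of height $i$ is chosen with probability $2^{i+4}/W$. For any distribution $Q$ on $\Omega\times\cR$, define
\[
\cost_x(Q)=\min\big\{\E\,\cost_x(T)+W\|Q-\E\,Q_T\|_1\big\},
\]
where the minimum is over all distributions of a random parse $T$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] $\cost_x(Q)$ is convex in $Q$ and $W$-Lipschitz in the $\ell_1$ norm.
\item[(b)] Let $\phi$ be the map of Fact \ref{align} from $x$ to $x'$, and let $\phi Q$ be the result of applying it to the sites. Then $\cost_{x'}(\phi Q)\le\cost_x(Q)+\ed(x,x')$.
\item[(c)] For $x\in C$ we have $W\,\E_Q\,g(x,\omega,\sigma)\ge\frac12\ed(x,Z)-\cost_x(Q)$.
\end{enumerate}
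\end{lemma}
\begin{proof}
Part (a) is immediate from the definition. For (b), apply $\phi$ to the cut points of each parse. By Fact \ref{align} its cost grows by at most $\ed(x,x')$, and applying a map does not increase the $\ell_1$ distance between distributions.

For (c), $W\,\E_{Q_T}g$ is at least the sum of (\ref{raw}) over the internal vertices of $T$. This sum telescopes to $\Psi_A(x)-\cost_x(T)$, where $A$ is the label of the root, and $\Psi_A(x)\ge\frac12\ed(x,Z)$. Now average over $T$ and use $|g|\le1$.
\end{proof}

From now on $\phi$ is the map from $q$ to $x^*$. It is used only in the analysis. Suppose $\ed(q,x^*)\le r$ and $\cost_q(Q)\le s$. Then (b) and (c) give
\begin{equation}\label{signal}
\ed(q,Z)\ge2s+3r+12\gamma W\quad\Longrightarrow\quad\E_Q\,g(x^*,\phi\omega,\sigma)\ge6\gamma.
\end{equation}

\subsection{Sound tests}

A {\em test} is a distribution $\beta$ on $\cR$. It is {\em sound} if $\beta(\sigma)\ge\gamma/|\cR|$ for all $\sigma$, and $g(z,\omega,\beta)\le\gamma$ for all $z\in Z$ and $\omega\in\Omega$. The sound tests form a convex polytope. A test {\em catches} $x\in C$ if $g(x,\omega,\beta)>3\gamma$ for some $\omega$. The following lemma is a routine sampling argument, given in Appendix \ref{apprare}.

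\begin{lemma}\label{rare}
With probability at least $1-e^{-m}$ over $Z$, every sound test catches a set of measure at most $1/L$.
\end{lemma}

The next lemma is the central step.

\begin{lemma}\label{exist}
For every $y\in B(c,K)$ there is a distribution $Q$ on $\Omega\times\cR$ with $\cost_y(Q)\le2\gamma W$, in which the conditional distribution of the rule given the site is always sound.
\end{lemma}
\begin{proof}
Cut $y$ and $c$ into $K$ pieces as in Fact \ref{sub}. Use the cut points of $y$, with $p_K=m$, and give the $j$th leaf the label with $c_A=c_j$ and $b_A=y_j$. For a vertex $v$, let $c_v$ be the concatenation of the pieces of $c$ below $v$. Every label we use at $v$ will have the height of $v$ and $c_A=c_v$. These labels share one function $\rho_A$, which we call $\rho_v$. Applying Fact \ref{sub} to both terms of the maximum shows that if $u$ has children $u0$ and $u1$, then
\begin{equation}\label{subrho}
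\rho_u(a_0a_1,b_0b_1)\le\rho_{u0}(a_0,b_0)+\rho_{u1}(a_1,b_1).
\end{equation}

Consider the following game. For each internal vertex $v$, the minimizer chooses a distribution of the string $b_A$ in the label at $v$. Let $\Psi_v$ be the resulting average of $\Psi_A$; at a leaf, $\Psi_v$ is the function of its fixed label. For each internal vertex $u$, the maximizer chooses a distribution $\lambda_u$ of pairs $(a_0,a_1)$ such that $a_0a_1$ is a substring of a string in $Z$. At the root, $a_0a_1$ must itself belong to $Z$. The payoff is
\[
V=\sum_{u\text{ internal}}\E_{\lambda_u}\big[\Psi_u(a_0a_1)-\Psi_{u0}(a_0)-\Psi_{u1}(a_1)\big],
\]
which is affine in the choice of each player.

We claim that for any $(\lambda_u)$ the minimizer can make $V\le0$. For an internal vertex $v$, let $\lambda_v^-$ be the distribution of $a_0a_1$ under $\lambda_v$. For a child $v=ue$, where $e\in\{0,1\}$, let $\lambda_v^+$ be the distribution of $a_e$ under $\lambda_u$. We collect the terms of $V$ that contain a given $\Psi_v$.
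\begin{itemize}
\item At an internal vertex other than the root, draw $b_A$ from $\frac12(\lambda_v^-+\lambda_v^+)$. The term $\ed(b_A,c_A)$ cancels. The mixed terms cancel too, because $\rho_v$ is symmetric. Hence
\[
\Psi_v(\lambda_v^-)-\Psi_v(\lambda_v^+)=\tfrac12\rho_v(\lambda_v^-,\lambda_v^-)-\tfrac12\rho_v(\lambda_v^+,\lambda_v^+).
\]
\item At the root, draw $b_A$ from $\lambda_v^-$. Since $\ed\le\rho_v$, we get $\Psi_v(\lambda_v^-)\le\frac12\rho_v(\lambda_v^-,\lambda_v^-)$.
\item At the $j$th leaf, $\ed(y_j,c_j)\le1$ gives $\rho_v(a,b)\le\ed(a,y_j)+\ed(b,y_j)$. Hence $-\Psi_v(\lambda_v^+)\le-\frac12\rho_v(\lambda_v^+,\lambda_v^+)$.
\end{itemize}
Adding these bounds and regrouping,
\[
2V\le\sum_{u\text{ internal}}\big[\rho_u(\lambda_u^-,\lambda_u^-)-\rho_{u0}(\lambda_{u0}^+,\lambda_{u0}^+)-\rho_{u1}(\lambda_{u1}^+,\lambda_{u1}^+)\big].
\]
Each bracket is at most $0$, by (\ref{subrho}) applied to two independent samples of $\lambda_u$. This proves the claim.

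By the minimax theorem, one choice of the minimizer works against all $(\lambda_u)$. Fix it, and let $t_u$ be the maximum of $\Psi_u(a_0a_1)-\Psi_{u0}(a_0)-\Psi_{u1}(a_1)$ over the pairs allowed at $u$. Then $\sum_ut_u\le0$. If $u$ has height $i$, the maximized expression differs from $\Delta$ by at most $2^{i+2}$, and the maximum of $\Delta$ is $0$ by Fact \ref{sub}. So $|t_u|\le2^{i+2}$.

Draw a parse $T$ by drawing the labels from the minimizer's distributions and giving each $u$ a random toll of mean $t_u$. Then $\E\,\cost_y(T)=\sum_ut_u\le0$. Let $\beta_u$ be the distribution of $\sigma_u$, and fix $z\in Z$ and a site $\omega$. All rules in the support of $\beta_u$ have the same height and the same value of $\Delta$. So either all their scores are at most $0$, or (\ref{score}) equals (\ref{raw}) for all of them. In the second case the average is at most $0$ by the definition of $t_u$. Thus $g(z,\omega,\beta_u)\le0$.

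Under $\E\,Q_T$, the conditional distribution of the rule given the site is a mixture of the tests $\beta_u$. Obtain $Q$ from $\E\,Q_T$ by replacing the rule, with probability $\gamma$, by a uniformly random rule. The conditional distributions become sound, and $\|Q-\E\,Q_T\|_1\le2\gamma$.
\end{proof}

\subsection{Filters with long messages}

If we can afford many children, the query can simply write down samples from its tests.

\begin{lemma}\label{long}
Let $L=m^4$. There are $m^{O(\delta^{-3}\log^5m)}$ filters, each of measure at most $1/m$, and a $\poly(m)$ time query procedure with the following property. With probability $1-o(m^{-2})$, either $\ed(q,Z)\le3\,\ed(q,x^*)+\delta K/2$, or the procedure names a filter that contains $x^*$.
\end{lemma}
\begin{proof}
Let $k=\lceil16\gamma^{-2}\ln m\rceil$ and $k'=\lceil3\gamma^{-1}\ln m\rceil$. A message consists of $k'$ lists of $k$ rules, so there are $|\cR|^{kk'}$ messages. The filter of a message contains $x$ if, for some list and some site, the average score of $x$ over the list exceeds $4\gamma$. Filters of measure above $1/m$ are discarded.

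The query computes $Q$ from Lemma \ref{exist} with $y=q$. It forms each list by drawing a site $\omega$ from $Q$ and then $k$ independent rules from the conditional distribution $\beta$.

Assume the conclusion of Lemma \ref{rare}. A string not caught by $\beta$ enters the filter through this list with probability at most $|\Omega|e^{-k\gamma^2/2}\le m^{-4}$. So the filter has expected measure at most $2k'm^{-4}$, and it is discarded with probability at most $2k'm^{-3}$.

If $\ed(q,Z)>3\,\ed(q,x^*)+\delta K/2$, then (\ref{signal}) applies with $s=2\gamma W$. It shows that $g(x^*,\phi\omega,\beta)>5\gamma$ with probability at least $\gamma$. This happens for one of the $k'$ lists, except with probability $m^{-3}$. That list then puts $x^*$ in the filter, except with probability $m^{-8}$.
\end{proof}

\section{Reducing the Space to Near Linear}\label{linear}

For near linear space, the number of filters must be close to the inverse of their measure. Assume $\eps=1/d$ for an integer $d\ge100$. A {\em family} is a list of at most $f^{1+4\eps}$ messages whose filters have measure at most $1/f$, for some $f$ with $m\le f\le m^{O(d^2)}$. It comes with a procedure by which the query chooses a message. The family {\em hits} if the chosen filter contains $x^*$. Set
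\[
L=m^{d+2},\qquad\ell=4d\ln m,\qquad H=6d^2\ln m,\qquad\theta=\eps/100,\qquad\eta=(\log m)^{-2}.
\]
Every sound test gives every rule probability at least $e^{-\ell}$. Hence $D(\beta\|\alpha)\le\ell$ for sound $\alpha$ and $\beta$. The construction will have $J=O(d^3\log\log m)$ steps, and we assume
\[
\ed(q,x^*)\le r,\qquad\text{where }r=\frac{\delta K}{12J+6}.
\]
Since $m$ is large, $2\eta W\le r$.

A {\em dictionary} $\cD$ is a finite set of sound tests, called {\em guesses}. An {\em $(s,\kappa)$-certificate} for a string $y$ over $\cD$ is a distribution of triples $(\omega,\alpha,\sigma)\in\Omega\times\cD\times\cR$ with three properties.
\begin{itemize}
\item The conditional distribution $\beta$ of $\sigma$ given $(\omega,\alpha)$ is always sound.
\item The distribution $Q$ of $(\omega,\sigma)$ has $\cost_y(Q)\le s$.
\item The {\em divergence} $\E\,D(\beta\|\alpha)$ is at most $\kappa$.
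\end{itemize}
The certificate has {\em spread} $\Lambda$ with respect to a distribution $\pi$ on $\cD$ if each guess $\alpha$ has probability at most $\Lambda\pi(\alpha)$.

By convexity, merging cases that have the same $(\omega,\alpha)$ preserves soundness and does not increase the divergence. So the $(s,\kappa)$-certificates for $y$ form a compact convex set. For the same reason, Lemma \ref{basic}(b) lets us {\em transfer} a certificate between $q$ and $x^*$, in either direction. This adds $r$ to $s$, keeps the bound $\kappa$, and does not change the distribution of the guess.

We aim to give $q$ a certificate with small spread and small divergence. In each of the next two lemmas, the query computes its certificate deterministically from $q$ and the stored data, and the proof refers to that certificate.

\subsection{Lowering the spread}

\begin{lemma}\label{prune}
Given $\cD,\pi,s,\kappa$ and an integer $j$ with $d<j\le66d^2$, we can construct a distribution $\pi'$ on $\cD$ and a random family with the following property. If $q$ has an $(s,\kappa)$-certificate with spread $m^j$ with respect to $\pi$, then one of the following holds.
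\begin{enumerate}
\item[(i)] $q$ has an $(s+3r,\kappa/(1-\eta))$-certificate with spread $m^{j-1}$ with respect to $\pi'$.
\item[(ii)] The family hits with probability at least $\eta/4$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Lambda=m^{j-1}/2$. For $x\in C$, let $\mathcal B_x$ be the set of distributions of the guess in $(s+r,\kappa)$-certificates for $x$. Let $C'$ be the set of $x$ with $\mathcal B_x\ne\emptyset$. The distribution $\nu$ of the guess in the query's certificate lies in $\mathcal B_{x^*}$, by transfer.

Take a saddle point of
\[
\frac1{|C|}\sum_{x\in C'}\langle\xi_x,\ \nu_x-\Lambda\pi'\rangle,
\]
minimized over $\nu_x\in\mathcal B_x$ and distributions $\pi'$, and maximized over $\xi_x\in[0,1]^{\cD}$. Optimality of $\xi_x$ gives
\[
e_x:=\sum_\alpha\max\{\nu_x(\alpha)-\Lambda\pi'(\alpha),0\}=\langle\xi_x,\nu_x-\Lambda\pi'\rangle.
\]
As $e_x\ge0$, we have $\langle\xi_x,\pi'\rangle\le1/\Lambda$. Optimality of $\pi'$ then gives, for every $\alpha$,
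\[
\frac1{|C|}\sum_{x\in C'}\xi_x(\alpha)\le\frac1{|C|}\sum_{x\in C'}\langle\xi_x,\pi'\rangle\le\frac1\Lambda.
\]
So the filter $F_\alpha=\{x\in C':\xi_x(\alpha)\ge\eta/2\}$ has measure at most $2/(\eta\Lambda)\le m^{2-j}$. The messages are $m^j$ independent samples from $\pi$. They form a family because $j/(j-2)\le1+4\eps$. The query chooses a message by Lemma \ref{reject}, applied to $\nu$.

Suppose $e_{x^*}>\eta$. Optimality of $\nu_{x^*}$ gives $\langle\xi_{x^*},\nu\rangle\ge\langle\xi_{x^*},\nu_{x^*}\rangle\ge e_{x^*}>\eta$. So $x^*\in F_\alpha$ with probability at least $\eta/2$ when $\alpha\sim\nu$, and (ii) holds.

Suppose $e_{x^*}\le\eta$. Take a certificate for $x^*$ that realizes $\nu_{x^*}$. Scale down the mass of each guess $\alpha$ to at most $\Lambda\pi'(\alpha)$, and renormalize. The tests $\beta$ are unchanged. The spread is at most $\Lambda/(1-\eta)\le m^{j-1}$, and the divergence is at most $\kappa/(1-\eta)$. The cost grows by at most $2\eta W\le r$. Transferring this certificate to $q$ gives (i).
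\end{proof}

\subsection{Lowering the divergence}

\begin{lemma}\label{refine}
Given $\cD,\pi$, $s\ge2\gamma W$ and $\kappa\in[\gamma^2/2,\ell]$, we can construct a random dictionary $\cD'\supseteq\cD$ with at most $e^{10H}$ new guesses, and a random family, with the following property. If $q$ has an $(s,\kappa)$-certificate over $\cD$ with spread $m^d$ with respect to $\pi$, then one of the following holds.
\begin{enumerate}
\item[(i)] With probability at least $1-e^{-m}$, $q$ has an $(s+3r,(1-\theta)\kappa)$-certificate over $\cD'$.
\item[(ii)] The family hits with probability at least $\kappa/(16\ell)$.
\end{enumerate}
\end{lemma}
\begin{proof}
{\em Predictions.} For $x\in C$, let $\Phi(x)$ be the least divergence of a certificate for $x$ over $\cD$ with cost at most $s+r$. Such certificates exist by Lemma \ref{exist}. Given sound tests $\beta_{x,\omega,\alpha}$, one for each pair $(\omega,\alpha)$, consider
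\begin{equation}\label{predict}
\E\,\ln\frac{\beta_{x,\omega,\alpha}(\sigma)}{\alpha(\sigma)},
\end{equation}
with $(\omega,\alpha,\sigma)$ drawn from such a certificate. This expression is linear in the certificate and concave in the tests. For a fixed certificate, it is maximized by the true conditional distributions of $\sigma$, and the maximum is the divergence. By the minimax theorem we can fix the tests $\beta_{x,\omega,\alpha}$ so that (\ref{predict}) is at least $\Phi(x)$ for all these certificates.

\smallskip\noindent{\em Construction.} For a test $\beta$ and a sequence $w$ of rules, let $\beta(w)$ be the probability of $w$ under independent draws from $\beta$. Let $\Pi_\alpha(w)$ be the average of $\beta_{x,\omega,\alpha}(w)$ over $x\in C$ and $\omega\in\Omega$. Let $\alpha_w$ be the distribution of the next rule after $w$ under $\Pi_\alpha$. It is a mixture of sound tests, so it is sound.

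Put $k_0=\lceil16H/\kappa\rceil$, which is polylogarithmic in $m$. Define a distribution $\Pi$ on messages $(\alpha,w)$ as follows: draw $\alpha$ from $\pi$, a length uniformly from $\{0,\dots,k_0\}$, and a sequence $w$ of that length from $\Pi_\alpha$. The filter of $(\alpha,w)$ is
\[
\{x\in C:\ \beta_{x,\omega,\alpha}(w)\ge e^{(1-\eps)H}\Pi_\alpha(w)\text{ for some }\omega\}.
\]
By Markov's inequality it has measure at most $|\Omega|e^{-(1-\eps)H}\le e^{-(1-2\eps)H}$. Our list consists of $e^{(1+\eps)H}$ samples from $\Pi$. It is a family because $(1+\eps)/(1-2\eps)\le1+4\eps$. To form $\cD'$, draw $e^{10H}$ further samples $(\alpha,w)$ from $\Pi$ and add the guesses $\alpha_w$ to $\cD$.

\smallskip\noindent{\em The query's experiment.} If $\Phi(x^*)\le(1-\theta)\kappa$, then (i) holds by transfer. So assume $\Phi(x^*)>(1-\theta)\kappa$. Draw $(\omega,\alpha)$ from the query's certificate, let $\beta$ be its test, and put $\beta^*=\beta_{x^*,\phi\omega,\alpha}$. For the certificate transferred to $x^*$, expression (\ref{predict}) equals $\E[D(\beta\|\alpha)-D(\beta\|\beta^*)]$. Therefore
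\begin{equation}\label{close}
\E\,D(\beta\|\beta^*)\le\theta\kappa.
\end{equation}
Let $Y=D(\beta\|\alpha)+\kappa$ and $k=\lceil16H/Y\rceil$. Then $Y\le2\ell\le2H$, $\E Y\le2\kappa$, $k\le k_0$ and $kY\le18H$.

Draw $k$ independent rules from $\beta$, and let $w_i$ be the sequence of the first $i$ of them. Put
\[
U_i=\ln\frac{\beta(w_i)}{\Pi_\alpha(w_i)},\qquad V_i=\ln\frac{\beta(w_i)}{\beta^*(w_i)}.
\]
Let $\tau$ be the first $i$ with $U_i>H$, or $k$ if there is none. Let $\mathcal E$ be the event $U_\tau>H$. Each increment of $U$ is at most $\ell$, so $U_i\le H+\ell$ for all $i\le\tau$. Hence, for any fixed message $(\alpha',w)$,
\begin{equation}\label{density}
\Pr[\alpha=\alpha'\text{ and }w\text{ is a prefix of }w_\tau]\le m^d\pi(\alpha')\,e^{H+\ell}\Pi_{\alpha'}(w)\le e^{(1+\eps)H}\Pi(\alpha',w).
\end{equation}
The last step uses $m^de^{\ell}(k_0+1)\le m^{6d}=e^{\eps H}$. The query chooses its message by applying Lemma \ref{reject} to the distribution of $(\alpha,w_\tau)$.

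\smallskip\noindent{\em Case 1: $\E[Y\mathbf 1_{\mathcal E}]>\kappa/2$.} Condition on $(\omega,\alpha)$. By optional stopping, $\E V_\tau\le kD(\beta\|\beta^*)$ and $\E e^{-V_\tau}=1$. The second identity shows that the negative part of $V_\tau$ has mean at most $1$. So $V_\tau>\eps H$ with probability at most $(kD(\beta\|\beta^*)+1)/(\eps H)$. Multiply by $Y$, average over $(\omega,\alpha)$, and use (\ref{close}):
\[
\E[Y\mathbf 1_{V_\tau>\eps H}]\le\frac{18H\theta\kappa+2\kappa}{\eps H}\le\frac\kappa4.
\]
Since $Y\le2\ell$, the event that $U_\tau>H$ and $V_\tau\le\eps H$ has probability at least $\kappa/(8\ell)$. On this event $\beta^*(w_\tau)\ge e^{(1-\eps)H}\Pi_\alpha(w_\tau)$, so $x^*$ lies in the filter of $(\alpha,w_\tau)$. Lemma \ref{reject} gives (ii).

\smallskip\noindent{\em Case 2: $\E[Y\mathbf 1_{\mathcal E}]\le\kappa/2$.} We first build a certificate that may use all the guesses $\alpha_w$. Run the experiment and choose $i$ uniformly from $\{0,\dots,k-1\}$. If $i<\tau$, replace the guess $\alpha$ by $\alpha_{w_i}$. Otherwise keep $\alpha$; this can happen only on $\mathcal E$. Finally draw a fresh rule $\sigma$ from $\beta$. The distribution of $(\omega,\sigma)$ is unchanged, and the conditional distributions of $\sigma$ are mixtures of sound tests.

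Given $(\omega,\alpha)$ and $w_i$, the mean of $U_{i+1}-U_i$ is $D(\beta\|\alpha_{w_i})$. So, given $(\omega,\alpha)$,
\[
\E\sum_{i<\tau}D(\beta\|\alpha_{w_i})=\E\,U_\tau\le2H.
\]
Hence the new divergence, even before merging, is at most
\[
\E[2H/k]+\E[Y\mathbf 1_{\mathcal E}]\le\E Y/8+\kappa/2\le3\kappa/4.
\]

It remains to restrict this certificate to $\cD'$. For a message $M=(\alpha,w)$, let $Q_M$ be the part of the certificate in which the guess was replaced by means of $M$. By (\ref{density}), $Q_M/\Pi(M)$ has mass at most $e^{2H}$. Replace $\sum_MQ_M$ by the average of $Q_M/\Pi(M)$ over the $e^{10H}$ messages sampled for $\cD'$. This keeps the conditional distributions sound.

The new mass of each pair $(\omega,\sigma)$ in this part is an unbiased average of $e^{10H}$ independent variables in $[0,\ell e^{2H}]$. So is the contribution of this part to the divergence before merging. There are at most $e^H$ such averages. By Hoeffding's inequality, all of them are within $e^{-2H}$ of their means with probability at least $1-e^{-m}$. After renormalizing, the distribution of $(\omega,\sigma)$ has moved by $O(e^{-H})$ in $\ell_1$. The cost is therefore at most $s+r$, and the divergence is at most $0.8\kappa$. This gives (i).
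\end{proof}

\subsection{Proof of the main theorems}

We first combine the last two lemmas into the construction of one node.

\begin{lemma}\label{node}
There is a random family such that, with probability at least $(\log m)^{-4}$, either $\ed(q,Z)\le\delta K$ or the family hits.
\end{lemma}
\begin{proof}
Start with a dictionary consisting of one sound test, with $s=2\gamma W$ and $\kappa=\ell$. By Lemma \ref{exist}, a sound test exists and $q$ has an $(s,\kappa)$-certificate with spread $1$.

A round begins with one application of Lemma \ref{refine}. We then let $\pi$ be uniform on the new dictionary. The dictionary never has more than $e^{11H}=m^{66d^2}$ elements, so every certificate has spread $m^{66d^2}$. The round continues with Lemma \ref{prune} for $j=66d^2,\dots,d+1$, which brings the spread back to $m^d$. After each step we update $\cD,\pi,s,\kappa$ as in alternative (i). None of this depends on the query.

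A round multiplies $\kappa$ by at most $(1-\theta)(1-\eta)^{-66d^2}\le1-\theta/2$. We stop after the first round that ends with $\kappa\le\gamma^2/2$. There are $O(d\log\log m)$ rounds, and hence $J=O(d^3\log\log m)$ steps. At the end $s=2\gamma W+3Jr$.

We add a last family, which has the single filter
\[
F=\big\{x\in C:\ \Pr_{\alpha\sim\pi}[\alpha\text{ catches }x]\ge\gamma m^{-d}\big\}.
\]
If the conclusion of Lemma \ref{rare} holds, then $F$ has measure at most $m^d/(\gamma L)\le1/m$ by Markov's inequality. If $F$ has measure above $1/m$, we discard it. The node keeps one of the $J+1$ families, chosen uniformly at random.

Suppose $\ed(q,Z)>\delta K$. With probability $1-o(1)$, neither the exceptional event of Lemma \ref{rare} nor any of those in Lemma \ref{refine}(i) occurs. Then either alternative (ii) holds at some step, or $q$ has a certificate with the final parameters.

In the second case $2s+3r+12\gamma W=\delta K$, so (\ref{signal}) gives $\E\,g(x^*,\phi\omega,\beta)\ge6\gamma$. By Pinsker's inequality $\E\|\beta-\alpha\|_1\le\sqrt{2\kappa}\le\gamma$, so $\E\,g(x^*,\phi\omega,\alpha)\ge5\gamma$. The guess therefore catches $x^*$ with probability at least $\gamma$. Since the spread is $m^d$, this gives $x^*\in F$.

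In both cases one of the families hits with probability $\Omega((\log m)^{-3})$, where the constant depends on $\eps$ and $\delta$. The node keeps that family with probability $1/(J+1)$.
\end{proof}

A {\em tree} on $(c,K,C)$ is built as follows. Draw $Z$ and the filters of Lemma \ref{node}, or those of Lemma \ref{long} in the case of Theorem \ref{three}. Recurse on each nonempty filter, with the same $c$ and $K$ and fresh randomness. Every path has at most $1+\log_mn\le2m+1$ nodes. The walk of the query cannot pass to a child containing $x^*$ forever. So if the event of the lemma occurs at each node on the walk, the query meets a sample that contains a close string.

The clusters come from the sparse covers of Awerbuch and Peleg \cite{AP90}. Appendix \ref{appcover} recalls the proof.

\begin{lemma}\label{cover}
For integers $R,d\ge1$, we can find in polynomial time clusters $C\subseteq P$ of total size at most $n^{1+1/d}$ with two properties. Each cluster lies within distance $(4d+2)R$ of a center $c\in P$. For each $z\in P$, some cluster contains $P\cap B(z,2R)$.
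\end{lemma}

For each $R=1,\dots,m$ we build this cover, and we build trees on its clusters. We take $K$ to be the least power of two that is at least $(4d+3)R$, so $4dR\le K\le14dR$.

The search starts from any $z\in P$ and stops if $z=q$. Otherwise let $R=\ed(q,z)$, and use the cluster that contains $P\cap B(z,2R)$. This cluster contains $x^*$, and $q\in B(c,K)$, as required. If the trees of the cluster produce a string closer to $q$ than $z$, we repeat with that string. If not, we return $z$. There are at most $m$ iterations. They use different values of $R$, and hence independent trees.

\begin{proof}[Proof of Theorem \ref{main}]
Take $\delta=1/(28d)$, so that $R/7\le\delta K\le R/2$. If $R\ge7(12J+6)\,\ed(q,x^*)$, then $\ed(q,x^*)\le r$. By Lemma \ref{node}, one tree then finds a string within distance $R/2$ of $q$ with probability at least
\[
p=(\log m)^{-4(1+\log_mn)}=(\log m)^{-4}\,n^{-4\log\log m/\log m}.
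\]
We build $\lceil m/p\rceil$ independent trees on each cluster, so such an iteration fails with probability at most $e^{-m}$. The approximation is therefore $O(J)$. A node takes time $m^{O(d^2)}$ to visit (Section \ref{impl}), which gives the query time.

A tree on $C$ has at most $|C|^{1+4\eps}$ leaves. This follows by induction, since a node has at most $f^{1+4\eps}$ children, each responsible for at most $|C|/f$ strings. A node does not store its set $C$, and it occupies space $m^{O(d^2)}$. We also have $1/p\le mn^{\eps}$, and each cover satisfies $\sum_C|C|^{1+4\eps}\le n^{1+5\eps}$. The total space is $n^{1+6\eps}m^{O(d^2)}$. Rescaling $\eps$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Use covers with $d=1$, take $\delta=\eps/28$, and build one tree on each cluster from Lemma \ref{long}. With probability $1-o(1/m)$, an iteration finds a string within distance $3\,\ed(q,x^*)+\eps R/4$ of $q$. This is less than $R$ whenever $R>(3+\eps)\,\ed(q,x^*)$. A tree has depth at most $\log_mn$ and degree $m^{O(\eps^{-3}\log^5m)}$. Only nodes with $|C|\ge m$ need to enumerate their messages. The bounds on space and preprocessing time follow.
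\end{proof}

\section{Implementation Discussion}\label{impl}

The game in Lemma \ref{exist} is a linear program of size $\poly(m,L)$. This is all the optimization that Theorem \ref{three} needs.

For Theorem \ref{main} we must also optimize over certificates. A linear function of $(Q_T,\cost_x(T))$ is a sum of terms, one for each leaf and one for each pair $(\omega_u,\sigma_u)$. We can minimize it over all parses by dynamic programming, with a table indexed by a label and an interval. By the equivalence of optimization and separation \cite{GLS88}, the convex hull of the vectors $(Q_T,\cost_x(T))$ has a polynomial time separation oracle. So does the constraint $\cost_x(Q)\le s$. Soundness and spread are explicit linear constraints on a certificate, and the divergence is convex.

Thus the query finds its certificate by solving a convex program of size $m^{O(d^2)}$. For this, a node stores $c$, $Z$, the data $\cD,\pi,s,\kappa$ of the chosen step, and the list of messages. For a family from Lemma \ref{refine} it also stores $\Pi_\alpha(w')$ for every prefix $w'$ of every listed message $(\alpha,w)$. The query then computes the probability of $(\alpha,w)$ in its experiment by summing over the sites, which is what Lemma \ref{reject} requires. The saddle point problems solved in preprocessing have size polynomial in $n$ and $m^{d^2}$.

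The proofs treat these programs as solved exactly. All the logarithms in them have arguments in $[e^{-\ell},e^{\ell}]$, so the functions involved have Lipschitz constant $m^{O(d^2)}$. The ellipsoid method therefore reaches additive error $\zeta=2^{-m^2}$ in polynomial time. We let the query exceed its bound on the divergence by $\zeta$, and relax the corresponding bound for database strings by $2\zeta$. An approximate saddle point satisfies the inequalities used for an individual string up to $O(n\zeta)\le2^{-m}$. All thresholds in the proofs are at least $m^{-O(d^2)}$, so these errors affect only constant factors.

The polynomials in $m$ are large, and we do not claim that the data structures are practical. We do not know whether a constant approximation is possible with polynomial space and query time $n^{o(1)}\poly(m)$.

\section{Appendix}

\subsection{Proof of Lemma \ref{rare}}\label{apprare}

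Let $\cR^+$ be the set of rules obtained by allowing all of $C$ in place of $Z$. Neither $\cR^+$ nor the scores of its rules depend on $Z$, and $\ln|\cR^+|=O(m\log m)$. Put $k=\lceil2\gamma^{-2}\ln(4n|\Omega|)\rceil=O(m\log^3m)$. For a list of $k$ rules from $\cR^+$, let its {\em set} consist of the strings in $C$ whose average score over the list exceeds $2\gamma$ at some site.

There are $\exp(O(m^2\log^4m))$ lists. The sample misses a fixed set of measure above $1/L$ with probability at most $e^{-m^3}$. So with probability at least $1-e^{-m}$, the sample meets the set of every list for which this set has measure above $1/L$. Assume this event.

Let $\beta$ be a test that catches a set of measure above $1/L$. By Hoeffding's inequality and a union bound, some list of $k$ rules has average score within $\gamma$ of $g(x,\omega,\beta)$ for all $x\in C$ and $\omega\in\Omega$. The set of this list contains every string caught by $\beta$, so it contains some $z\in Z$. Then $g(z,\omega,\beta)>\gamma$ for some $\omega$, and $\beta$ is not sound. \qed

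\subsection{Proof of Lemma \ref{cover}}\label{appcover}

Keep a list of the balls $P\cap B(z,2R)$ for $z\in P$. While the list is nonempty, let $Y$ be one of its balls, with center $c$. Let $Y'$ be the union of the listed balls that meet $Y$. If $|Y'|>n^{1/d}|Y|$, replace $Y$ by $Y'$ and recompute $Y'$. Otherwise output the cluster $Y'$ with center $c$, and delete from the list all balls that meet $Y$.

The set $Y$ is replaced at most $d-1$ times, so $Y'$ lies within distance $(2d+1)\cdot2R$ of $c$. Each deleted ball lies in the cluster just output. The final sets $Y$ of different clusters are disjoint, since later ones are unions of balls that miss the earlier ones. Hence the clusters have total size at most $n^{1+1/d}$. \qed

\end{document}
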